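\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cJ{\mathcal J}
\def\rd{{\rm d}}\def\std{{\rm std}}\def\fr{{\rm fr}}\def\id{{\rm id}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sign}{sign}

\title{Exotic spheres as obstructions to exact fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
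We give an obstruction to Liouville fillings of contact manifolds that takes values in the stable homotopy groups of spheres. The $(+1)$-surgery along the Legendrian unknot in $S^{2n-1}$, parametrized by a diffeomorphism $f$ of $S^{n-1}$, has a symplectically aspherical filling only if twice the twisted sphere of $f$ bounds a parallelizable manifold. For odd $n$, parity prevents any obstruction by augmentations or torsion in symplectic field theory. As a result, in infinitely many dimensions, $S^{n-1}\times S^n$ carries a tight contact structure without Liouville fillings that has the same almost contact class and the same short Reeb orbits as the subcritically fillable one. This answers, for exact and aspherical fillings, Zhou's question whether higher dimensional moduli spaces can obstruct fillings.
\end{abstract}
\maketitle

\section{Introduction}
A contact manifold that bounds a symplectic manifold is tight, but many tight contact manifolds do not bound. Explaining why is one of the basic problems of contact topology. In dimension at least $5$, the main tool is the theory of holomorphic curves.

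Symplectic field theory (SFT) \cite{EGH} organizes the counts of rigid curves. A filling gives an augmentation of the resulting algebra. Fillings are therefore obstructed by the vanishing of contact homology, by the algebraic torsion of Latschev and Wendl \cite{LW}, and by the algebraic planar torsion of Moreno and Zhou \cite{MZ}. Zhou \cite[Theorem A]{Z3} showed that the last of these accounts for all previously known examples without strong or weak fillings in dimension at least $5$. He asked \cite[Question 1.1]{Z3} whether there are obstructions to such fillings beyond augmentations, and whether obstructions can arise from higher dimensional moduli spaces, as in Floer homotopy theory. In this paper we construct such an obstruction for Liouville fillings. It applies more generally to \emph{aspherical} fillings, that is, strong fillings whose symplectic form vanishes on $\pi_2$.

Let $n\ge5$. An orientation preserving diffeomorphism $f$ of $S^{n-1}$ defines a homotopy sphere $\Sigma_f=D^n\cup_fD^n$. Every element of the group $\Theta_n$ of homotopy spheres arises in this way. Those that bound parallelizable manifolds form the subgroup $bP_{n+1}$. Let $j:S^{n-1}\to(S^{2n-1},\xi_\std)$ be the real sphere, which is the standard Legendrian unknot, and let $Y_f$ be the contact $(+1)$-surgery along the parametrized Legendrian $j\circ f$. Then $Y_{\id}\cong S^{n-1}\times S^n$ is the boundary of the subcritical Weinstein domain $D^*S^{n-1}\times D^2$.

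\begin{theorem}\label{thm:main}
Let $n\ge 5$ and $f\in\Diff^+(S^{n-1})$.
\begin{enumerate}
\item\label{m1} If $Y_f$ has an aspherical filling, then $2\Sigma_f\in bP_{n+1}$.
\item\label{m2} If $n$ is odd, then $Y_f$ has contact forms $\alpha_i$, all bounded above by one fixed contact form, and there are $L_i\to\infty$, such that every Reeb orbit of $\alpha_i$ with period less than $L_i$ is non-degenerate and has even SFT degree. These orbits have the same periods and linearized return maps as those of a similar sequence of forms on $Y_{\id}$.
\item\label{m3} If $n$ is odd and $\Sigma_f$ has odd order, then $Y_f$ and $Y_{\id}$ are isomorphic as almost contact manifolds.
\end{enumerate}
\end{theorem}

The differentials of SFT are odd, so by \eqref{m2} they vanish below action $L_i$. This gives the following examples, the first of which has dimension $25$.

\begin{corollary}\label{cor:examples}
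Let $p$ be an odd prime and $n=2p^2-5$. In the almost contact class of $\partial(D^*S^{n-1}\times D^2)=S^{n-1}\times S^n$ there is a contact structure with the following properties.
\begin{enumerate}
\item It has no aspherical filling, and in particular no Liouville filling.
\item Its contact homology algebra and its rational SFT have augmentations over $\C$. Hence it is tight and has infinite algebraic planar torsion.
\end{enumerate}
The same holds for every odd $n$ such that $\Theta_n/bP_{n+1}$ has non-trivial odd torsion.
\end{corollary}
\begin{proof}
Toda's element $\alpha_1\beta_1\in\pi^s_n$ has order $p$, see \cite[\S4.4]{Ra}. It is not in the image of the $J$-homomorphism, which has no odd torsion in degrees $n\equiv1\pmod 4$. By \cite{KM}, $\Theta_n$ is finite and $\Theta_n/bP_{n+1}$ has index at most $2$ in the cokernel of the $J$-homomorphism. So there is a $\Sigma_f\notin bP_{n+1}$ of odd order, and then $2\Sigma_f\notin bP_{n+1}$. Now apply Theorem \ref{thm:main} and Proposition \ref{prop:aug}.
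\end{proof}

In particular, the parametrization can change the result of a $(+1)$-surgery, and even its Stein fillability, without changing the almost contact manifold. There is also a consequence for Dehn twists. Dimitroglou Rizell and Evans \cite{DRE} showed that a Dehn twist can depend on the parametrization of its sphere. Let $\tau$ and $\tau_f$ be the twists of $T^*S^{n-1}$ along the zero section, parametrized by $\id$ and by $f$.

\begin{corollary}
If $2\Sigma_f\notin bP_{n+1}$, then $\tau\circ\tau_f^{-1}$ is not isotopic, through compactly supported symplectomorphisms, to a product of right-handed Dehn twists.
\end{corollary}
\begin{proof}
The standard sphere is the open book with monodromy $\tau$, and the zero section of a page is the unknot. So $Y_f$ is the open book with monodromy $\tau\circ\tau_f^{-1}$. A positive factorization would give it a Weinstein filling.
\end{proof}

To obstruct a filling of a $(+1)$-surgery, one glues it to the surgery cobordism and contradicts a rigidity property of the convex end. This strategy is used in \cite{CET} in dimension $3$, and in \cite{Z2,Z3} in general, where the rigidity is homological. The rigidity that we use concerns a smooth structure.

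\begin{theorem}\label{thm:disk}
Let $B$ be an aspherical filling of $(S^{2n-1},\xi_\std)$, $n\ge5$. Let $D\subset B$ be a contractible Lagrangian that is cylindrical near its boundary, with $\partial D=j(S^{n-1})$. Then the homotopy sphere $\Sigma=D\cup_jD^n$ satisfies $2\Sigma\in bP_{n+1}$.
\end{theorem}

The idea of bounding a Lagrangian homotopy sphere by a framed moduli space is due to Abouzaid \cite{Ab}. It was developed by Ekholm and Smith \cite{ES} for immersions into $\C^n$, and by Porcelli and Smith \cite{PS} in stably framed Liouville manifolds. Bordism classes of spaces of lines are studied by Smith and Ward \cite{SW}. In our situation $B$ is not known to be symplectically standard, so we cannot displace $D$ in $\C^n$. Instead we insert $B$ into a complex quadric, where disks of minimal area degenerate in only one way. The proof of Theorem \ref{thm:main} needs no virtual techniques.

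The standard $\R P^{2n-1}$, for the values of $n$ treated in \cite{Z1,GN}, is an earlier example with even Reeb orbits and no Liouville filling. The obstruction there is homological. In Corollary \ref{cor:examples} the manifold is highly connected, it has a Stein fillable twin, and the obstruction is a framed bordism class of dimension $n$.

Our proof uses asphericity in an essential way. So we do not settle Zhou's question for arbitrary strong or weak fillings, and the following remains open.

\begin{question}
Are the contact manifolds in Corollary \ref{cor:examples} strongly fillable?
\end{question}

\section{Parametrized $(+1)$-surgeries}\label{s:surgery}
Throughout, $m=n-1$. Let $\iota:S^m\to(Y^{2m+1},\alpha)$ be a Legendrian embedding. It extends to an embedding of $[-\epsilon,\epsilon]_z\times D_\delta$ on which $\alpha=\rd z+\lambda$. Here $D_\delta=\{|p|\le\delta\}\subset T^*S^m$ is defined by the round metric, and $\lambda$ is the canonical form. We call $\{0\}\times D_\delta$ the \emph{ribbon}.

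Fix a smooth non-increasing function $\chi:[0,1]\to[0,\pi]$ that equals $\pi$ near $0$ and $0$ near $1$, and has $\chi'<0$ wherever $0<\chi<\pi$. The two model Dehn twists move $(q,p)$ by the unit speed geodesic flow for time $\pm\chi(|p|/\delta)$, and are antipodal on the zero section. Let $\sigma$ be the left-handed one; the sign will play no role. We have $\sigma^*\lambda=\lambda+\rd h$, where $h$ vanishes near $\partial D_\delta$ and $|h|=O(\delta)$. For small $\delta$, the $(+1)$-surgery along $\iota$ replaces $[-\epsilon,\epsilon]\times D_\delta$ by
\[
\big(\{(z,x)\mid -\epsilon\le z\le\epsilon+h(x)\},\ \rd z+\lambda\big),
\]
where the top is glued by $(z,x)\mapsto(z-h(x),\sigma(x))$. Thus a Reeb trajectory that enters the bottom at $x$ leaves the top at $\sigma(x)$. The resulting contact manifold depends only on the Legendrian isotopy class of the embedding $\iota$.

The same operation can be described as the removal of a Weinstein handle, see \cite{Av1,CE,CMP}. That is, there is a Weinstein cobordism from the surgered manifold to $Y$ with a single $n$-handle, whose Lagrangian co-core $D^n$ has boundary parametrized by $\iota$.

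\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m3}]
The handle, with its almost complex structure, depends only on the formal Legendrian isotopy class of $\iota$. So it suffices to show that $j$ and $j\circ f$ are formally isotopic. We count formal classes as in \cite[Appendix A]{Mu}.

All embeddings $S^m\to S^{2m+1}$ are smoothly isotopic. The formal Legendrian structures on a given embedding are the sections of a bundle over $S^m$. Its fiber is the homotopy fiber of the map from $U(m)$ to the Stiefel manifold $V=V_m(\R^{2m+1})$. This fiber is connected, and its $m$th homotopy group lies in an exact sequence between $\pi_{m+1}(V)$ and $\pi_m(U(m))$. Since $m$ is even, these groups are $\Z/2$ and $0$. Hence there are at most two formal classes of parametrized Legendrian spheres. The group $\pi_0\Diff^+(S^m)\cong\Theta_n$ acts on this set by precomposition, and an element of odd order acts trivially.
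\end{proof}

\section{Symplectic field theory and framed bordism}
\subsection{Augmentations}
A non-degenerate Reeb orbit with linearized return map $P$ has SFT degree $\mu_{CZ}+n-3$. This is even exactly when $\det(1-P)>0$. The next definition is a parity version of Lazarev's asymptotic dynamical convexity \cite{La}.

\begin{definition}
A contact manifold is \emph{asymptotically even} if there are contact forms $\alpha_i\le\alpha_0$ and numbers $L_i\to\infty$ such that every Reeb orbit of $\alpha_i$ with period less than $L_i$ is non-degenerate and has even degree.
\end{definition}

We use contact homology as constructed by Pardon \cite{Pa} and rational SFT as constructed by Moreno and Zhou \cite{MZ}. In both theories a non-degenerate contact form gives a $\Z/2$-graded rational vector space, spanned by words in the good Reeb orbits, with an odd differential $\partial$. An exact cobordism gives an even morphism. Differentials and morphisms do not increase the total action of a word, and augmentations pull back under morphisms.

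An augmentation $\varepsilon$ assigns a number to each orbit in contact homology, and to each finite multiset of orbits in rational SFT. These numbers must satisfy one equation $\varepsilon(\partial w)=0$ for each word $w$. This equation is a polynomial with rational coefficients. It involves only the finitely many unknowns whose action is at most that of $w$.

\begin{proposition}\label{prop:aug}
If $Y$ is asymptotically even, then its contact homology algebra and its rational SFT have augmentations over $\C$. Consequently its contact homology is non-zero, its algebraic planar torsion is infinite, and it is tight.
\end{proposition}
\begin{proof}
Fix a non-degenerate form $\alpha>\alpha_0$, and consider the augmentation equations of $\alpha$ for words of action less than $L$. Choose $i$ with $L_i>L$. Perturb $\alpha_i$ to a non-degenerate form, still smaller than $\alpha$, without changing its orbits of period less than $L$. All words of action less than $L$ for this form are even, so $\partial$ vanishes on them. Setting all unknowns to zero therefore solves its equations below $L$. Pulling back along the cobordism between the two forms solves the equations of $\alpha$ below $L$.

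So every finite set of the equations has a solution. Hence the equations generate a proper ideal in a polynomial ring over $\Q$ with countably many variables. The quotient by a maximal ideal containing it is a countable field of characteristic zero, and so embeds in $\C$. This gives the augmentations.

An augmentation shows that the unit is not exact. Finally, overtwisted manifolds have zero contact homology \cite{BvK,CMP}.
\end{proof}

The same argument applies to any construction of SFT in all genera that has the formal properties above.

\subsection{Framings}
All framings are stable framings of the tangent bundle. Let $C_n$ be the quotient of $\Omega_n^\fr=\pi_n^s$ by the image of the $J$-homomorphism, that is, by the classes of all framings of $S^n$. By Kervaire and Milnor \cite{KM}, every homotopy sphere $S$ has a framing, its class $[S]\in C_n$ does not depend on the framing, and $S\mapsto[S]$ is a homomorphism $\Theta_n\to C_n$ with kernel $bP_{n+1}$.

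\begin{lemma}\label{lem:skeleton}
Let $M$ be a closed $n$-manifold, $n\ge5$. Two framings of $M$ that are homotopic over the $(n-3)$-skeleton have the same class in $C_n$.
\end{lemma}
\begin{proof}
The framings differ by a map $M\to SO$ that factors, up to homotopy, through a based map $b:Z\to SO$, where $Z=M/M^{(n-3)}$. Twisting framings by $b$ defines a homomorphism $\Omega^\fr_n(Z)\to\Omega_n^\fr$. The space $Z$ is $(n-3)$-connected and $n\le 2n-5$. So $\pi_n(Z)\to\widetilde\Omega^\fr_n(Z)$ is onto by Freudenthal's theorem. Thus $M\to Z$, with the first framing, is bordant to the disjoint union of the constant map on $M$ and a map $S^n\to Z$. Twisting does not change the first piece, and it turns the second into some framing of $S^n$.
\end{proof}

\section{Reeb orbits of $Y_f$}
In \S\ref{ss:box} we find the closed orbits created by the surgery in a Darboux chart. In \S\ref{ss:shrink} we shrink the chart so that all other new orbits are long, and prove Theorem \ref{thm:main}\eqref{m2}. In this section $m$ is even.

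\subsection{The local model}\label{ss:box}
Let $\R^{2m+1}=\C^m_w\times\R_z$ have the contact form $\rd z+\lambda_0$, where $\lambda_0$ is the radial primitive of the standard symplectic form $\omega_0$. The standard unknot is the Legendrian lift of the Whitney sphere
\[
\{(1+it)x\mid (x,t)\in\R^m\times\R,\ |x|^2+t^2=1\}\subset\C^m .
\]
It has one Reeb chord, over the transverse double point at the origin. We use $j$ also for the parametrization of this unknot in the isotopy class of the real sphere. Let the chord go from $j(a)$ to $j(b)$. After isotopies of $j$ and $f$, we may assume that $a\ne-b$ in $S^m$ and that $f$ is the identity near $a$ and $b$. We get a ribbon for $j\circ f$ by composing one for $j$ with the cotangent lift of $f$.

Orbits of surgered manifolds are usually described by cyclic words in chords; see \cite{BEE} for $(-1)$-surgeries and \cite{Av2} for dimension $3$. We check directly what we need.

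\begin{proposition}\label{prop:local}
For small $\delta$, the $(+1)$-surgery of $\R^{2m+1}$ along $j\circ f$ has at most one simple closed Reeb orbit. All its iterates are non-degenerate and even. Its existence, period and linearized return map do not depend on $f$.
\end{proposition}
\begin{proof}
For small $\delta$, the projection of the ribbon to $\C^m$ is injective except on two regions, which lie over $O(\delta)$-neighborhoods of $a$ and $b$. Vertical lines identify the first region with the second by the restriction of a fixed symplectomorphism germ
\[
\kappa:(T^*S^m,(a,0))\to(T^*S^m,(b,0)).
\]
Closed Reeb orbits correspond to periodic points of the partially defined map $\kappa\circ\sigma$. Neither $\kappa$ nor $\sigma$ involves $f$, and the same is true of the travel times. This proves the last claim.

Write a periodic orbit as
\[
(q_i,\delta v_i)\overset{\sigma}{\longmapsto}(q_i',\delta v_i')\overset{\kappa}{\longmapsto}(q_{i+1},\delta v_{i+1}),\qquad i\in\Z,
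\]
with $q_i$ near $b$ and $q_i'$ near $a$. The distance between $q_i$ and $q_i'$ lies in $(0,\pi)$. So they are joined by a unique geodesic of length at most $\pi$, and that length determines $|v_i|$ through $\chi$. Hence $(v_i,v_i')$ is a smooth function of $(q_i,q_i')$, and this function does not depend on $\delta$.

Transversality of the double point says that the derivative $G:T_aS^m\to T_b^*S^m$ of the fiber coordinate of $\kappa$ along the zero section is invertible. Hence $(q_i',q_{i+1})$ is a function of $(v_i',v_{i+1})$ with Lipschitz constant $O(\delta)$.

Combining these two facts, the supremum distance $d$ between any two such sequences satisfies $d\le O(\delta)\,d$. So for small $\delta$ there is at most one sequence. It equals its own shift, so it is a fixed point.

Let $P$ be the derivative of $\kappa\circ\sigma$ at the fixed point. Let $F:T_b^*S^m\to T_aS^m$ be the derivative of
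\[
v\longmapsto\exp_b\big(\pm\chi(|v|)\,v/|v|\big)
\]
at the preimage of $a$. The only entry of $\rd\sigma$ that is unbounded as $\delta\to0$ is $\partial q'/\partial p=\delta^{-1}(F+o(1))$. Therefore $\delta P$ converges to a block matrix $\left(\begin{smallmatrix}0&*\\0&GF\end{smallmatrix}\right)$. So $P$ has $m$ eigenvalues $\mu_1,\dots,\mu_m$ of large modulus, with $\delta\mu_l$ close to the eigenvalues of $GF$. Since $P$ is symplectic, the other eigenvalues are the $\mu_l^{-1}$. It follows that all iterates are non-degenerate, and
\[
\sign\det(1-P^k)=(-1)^m\big(\sign\det GF\big)^k .
\]

It remains to see that $\det GF>0$. Orient $S^m$. As $m$ is even, overall signs of $F$ and $G$ do not affect their determinants. The map $v\mapsto\chi(|v|)v/|v|$ reverses only the radial direction, and $\exp_b$ preserves orientation. So $\det F<0$.

Up to sign, $G$ is the pairing of the two tangent planes at the double point by $\omega_0$. These planes have bases $(1+i)e_l$ and $(1-i)e_l$, in which the pairing is $\pm2$ times the identity matrix. The two bases come from the poles $t=\pm1$, where $e_1,\dots,e_m$ gives opposite orientations of the sphere. So $\det G<0$.
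\end{proof}

\subsection{Shrinking the surgery}\label{ss:shrink}
\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m2}]
Realize $(S^{2n-1},\xi_\std)$ as an ellipsoid with Reeb flow $z_k\mapsto e^{2\pi i\nu_kt}z_k$. Take the $\nu_k$ rationally independent, with $\nu_1=1$ and $\nu_2=\sqrt2$. The closed orbits are the iterates of the $n$ coordinate circles. They are non-degenerate and elliptic, hence even.

Choose a strict Darboux chart $\{|w|<10c,\ |z|<10c\}$ on whose closure $z_1z_2\ne0$. Let $\mu_s(w,z)=(sw,s^2z)$, and consider the boxes
\[
\Pi_s=\mu_s\big(\{|w|\le c,\ |z|\le c\}\big),\qquad 0<s\le1 .
\]
Scale the surgery of Proposition \ref{prop:local} to take place in the interior of $\Pi_1$, with $\delta$ small enough for both $f$ and $\id$. Let $\beta_s$ be the contact form obtained by transporting this surgery into $\Pi_s$ by $\mu_s$.

A closed orbit of $\beta_s$ that misses $\Pi_s$ is a closed orbit of the ellipsoid. One that stays in the surgered box is described by Proposition \ref{prop:local}. Any other closed orbit contains a trajectory of the ellipsoid that starts in $\Pi_s$, leaves the chart, and returns to $\Pi_s$. Its length $T$ is bounded away from zero. Since $\Pi_s$ has diameter $O(s)$, both $T$ and $\sqrt2\,T$ lie within $O(s)$ of integers. For $k\ge1$, the distance from $k\sqrt2$ to $\Z$ is at least $1/(4k)$. So $T\ge c'/s$ for small $s$, with $c'>0$ independent of $s$.

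We now compare the forms. Choose compactly supported functions $\rho(w)\in[0,1]$ and $\zeta(z)$ in the chart, with $\rho=1$ near $\{|w|\le c\}$, $\zeta(z)=z$ near $[-c,c]$, and $\zeta'\ge-\frac14$ everywhere. The flow of the contact Hamiltonian $-2\rho(w)\zeta(z)$ at time $\log(1/s)$ agrees with $\mu_s$ near $\Pi_1$. The logarithm of its conformal factor grows at the rate $-2\rho\zeta'\le\frac12$. It therefore induces a contactomorphism $\Psi_s$ between the surgered manifolds with
\[
\Psi_s^*\beta_s\le s^{-1/2}\beta_1 .
\]
The forms $s^{1/2}\Psi_s^*\beta_s$ are bounded above by $\beta_1$. Their orbits of period less than $c's^{-1/2}$ are all of the first two kinds, so they are non-degenerate, even and independent of $f$. Now let $s\to0$.
\end{proof}

\section{Non-existence of fillings}
In \S\ref{ss:close} we insert the pair $(B,D)$ of Theorem \ref{thm:disk} into a quadric. In \S\ref{ss:lines} we construct a proper map of degree $2$ from a space of lines. In \S\ref{ss:disks} we show that the preimage of a Lagrangian homotopy sphere bounds a space of disks. In \S\ref{ss:frame} we frame these spaces, and in \S\ref{ss:proof} we finish the proofs.

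\subsection{Closing up}\label{ss:close}
By the Eliashberg--Floer--McDuff theorem \cite[Theorem 1.5]{Mc}, an aspherical filling of the standard sphere is diffeomorphic to a ball. We only use that $B$ is contractible.

Let $Q=\{z_0^2=z_1^2+\dots+z_{n+1}^2\}\subset\C P^{n+1}$, with complex structure $J_0$ and with the Fubini--Study form for which lines have area $1$. Let $H=Q\cap\{z_0=0\}$. The real locus $L\cong S^n$ is Lagrangian, and it is a deformation retract of $Q\setminus H$. Fix a point $o\in L$ and a Darboux chart around $o$ in which $L=\R^n$. Let $K\subset Q\setminus H$ be a small Hamiltonian perturbation of $L$ that misses $o$.

Outside a compact set, the completion of $(B,D)$ is $(\C^n,\R^n)$. After rescaling the symplectic form of $B$, we can therefore replace the ball $B_r$ of any small radius $r$ around $o$ by a copy of $B$. We take $r$ so small that $B_r$ misses $K$ and $H$. This gives a closed symplectic manifold $X$ containing $H$, the standard Lagrangian sphere $K$, and the Lagrangian homotopy sphere
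\[
\Sigma=(L\setminus B_r)\cup D
\]
of Theorem \ref{thm:disk}. Put $T=X\setminus H$.

Since $B$ is contractible, collapsing it onto $B_r$ gives homotopy equivalences $X\to Q$ and $T\to Q\setminus H$. This has two consequences.
\begin{enumerate}[(i)]
\item The inclusions of $\Sigma$ and $K$ into $T$ are homotopy equivalences. We orient $\Sigma$ and $K$ so that they are homologous.
\item For $S\in\{\Sigma,K\}$, we have $H_2(X,S)=H_2(X)=\Z A$, where $A$ is the class of a line. It satisfies $\omega(A)=A\cdot H=1$ and $c_1(A)=n$.
\end{enumerate}

Let $\cJ$ be the contractible space of tame almost complex structures on $X$ that agree with $J_0$ at the points of $H$. For $J\in\cJ$, every non-constant holomorphic sphere, and every non-constant holomorphic disk with boundary on $S$, has area at least $1$.

By positivity of intersections, a sphere or disk in class $A$ that is not contained in $H$ meets $H$ at exactly one point of its domain, transversely. The nearby points of the domain are injective points. So the usual transversality results \cite[\S\S3.2, 3.4]{MS}, including transversality of evaluation maps, hold for generic $J\in\cJ$. They still hold if $J$ is prescribed on a small neighborhood of $S$.

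\subsection{Lines}\label{ss:lines}
Fix a line $\ell\subset H$ and a holomorphic double cover $g:S^2\to\ell$. For $s\in S^2$, let $N_s$ be the normal line of $H$ at $g(s)$, with its Hermitian metric. If $u$ is a holomorphic map defined near $0\in N_s$ with $u(0)=g(s)$, let $\nu(u)\in\operatorname{End}(N_s)=\C$ be the normal component of $\rd u(0)$. Define
\[
\cU=\big\{(s,u)\ \big|\ u:N_s\cup\{\infty\}\to X \text{ is $J$-holomorphic},\ [u]=A,\ u(0)=g(s),\ \nu(u)=1\big\},
\]
and put $\ev(s,u)=u(\infty)\in T$. The condition $\nu=1$ only fixes the parametrization. For generic $J$, the space $\cU$ is a manifold of dimension $4n-2n-2+2=2n$, with the usual orientation.

\begin{lemma}\label{lem:degree}
The map $\ev:\cU\to T$ is proper. If $r$ is small enough, it has degree $2$.
\end{lemma}
\begin{proof}
Spheres in class $A$ have minimal area, so they are compact up to reparametrization. If $u(\infty)$ stays in a compact subset of $T$, then the limit is not contained in $H$, and its two marked points are distinct. This proves properness. The same argument works for paths in $\cJ$, so the degree does not depend on $J$.

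In $(Q,J_0)$ all lines are regular. Through a general point $x$ there is exactly one line that meets $\ell$, namely the line joining $x$ to the point of $\ell$ in the tangent hyperplane at $x$. Choose $x$ so that this line misses $o$ and $x$ is a regular value of the evaluation map for $Q$. Since $g$ has degree $2$, the line gives two positive points of $\ev^{-1}(x)$.

Take $J=J_0$ outside $B_r$. We claim that for small $r$ there are no other points in $\ev^{-1}(x)$. Otherwise there are $r_i\to0$ and curves in class $A$ that pass through $x$, meet $\ell$, and enter the inserted copy of $B$. Their parts in $Q\setminus B_{r_i}$ are analytic curves of area at most $1$. By Bishop's theorem \cite{Bi}, a subsequence converges to an analytic curve in $Q\setminus\{o\}$ of area at most $1$. Its closure is an algebraic curve of degree one that contains $x$ and $o$ and meets $\ell$. This contradicts the choice of $x$.

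The two points are regular, so the count persists under a small generic perturbation of $J$.
\end{proof}

We fix such an $r$ from now on.

\subsection{Disks}\label{ss:disks}
Let $S\in\{\Sigma,K\}$. Give $S$ a real analytic structure. Identify a neighborhood of $S$ in $X$ with a neighborhood of $S$ in its complexification, in such a way that the complex structure is tame. Choose a generic $J\in\cJ$ that equals this complex structure near $S$. Then $\ev$ is transverse to $S$.

For $t\ge0$ let $D_{s,t}=\{z\in N_s\cup\{\infty\}\mid |z|^2\le 1/t\}$. Let $\cW_S$ be the set of triples $(s,t,u)$, where $u:D_{s,t}\to X$ is $J$-holomorphic, $[u]=A$, $u(0)=g(s)$, $\nu(u)=1$, and
\[
u(\partial D_{s,t})\subset S\quad\text{if } t>0,\qquad\qquad u(\infty)\in S\quad\text{if } t=0.
\]
The Maslov index of $A$ is $2n$. So the part with $t>0$ is a manifold of dimension $3n-2n-2+2+1=n+1$. The part with $t=0$ is the closed $n$-manifold $\ev^{-1}(S)$.

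\begin{proposition}\label{prop:W}
$\cW_S$ is a compact smooth manifold with boundary $\ev^{-1}(S)$.
\end{proposition}
\begin{proof}
Apply Gromov compactness \cite{Fr} to a sequence of disks. Since $A$ has minimal area, the limit has exactly one non-constant component. If that component is a disk, then it meets $H$ transversely at the limit of the marked point, and the sequence converges in the part $t>0$. If it is a sphere, then it is attached to a constant disk. So it meets $S$, is not contained in $H$, and meets $H$ transversely. In this case $t\to0$, and the maps converge on compact subsets of $N_s$ to some $u_0$ with $u_0(\infty)\in S$. The rest of the disk converges to the point $u_0(\infty)$. This proves compactness.

It remains to give charts near a point $(s_0,0,u_0)$. It is convenient to drop the condition $\nu=1$ first. The group $\C^*$ acts on the larger space by $(t,u)\mapsto(|c|^2t,u(c\,\cdot))$, which multiplies $\nu$ by $c$. So $1$ will be a regular value of $\nu$.

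Trivialize the lines $N_s$ near $s_0$ and put $w=1/z$, so that $D_{s,t}=\{|w|^2\ge t\}$. Take a holomorphic chart $(\C^n,\R^n)$ for $(X,S)$ around $u_0(\infty)$. Choose $\rho>0$ so that $u_0$ maps $\{|w|\le2\rho\}$ into a small ball in this chart. A nearby solution $u$ maps the annulus $\{\sqrt t\le|w|\le\rho\}$ into the chart, where it has a Laurent expansion $\sum a_kw^k$. On $|w|^2=t$ we have $\bar w=t/w$. So the boundary condition is equivalent to
\begin{equation}\label{eqn:bc}
a_{-k}=t^k\,\overline{a_k}\qquad\text{for all } k\ge0 .
\end{equation}
For $t=0$, this says that $u$ extends holomorphically over $w=0$ with a real value there.

Conversely, let $u$ be a holomorphic map on the fixed disk $\Delta=\{|w|\ge\rho\}$ that is $W^{1,p}$-close to $u_0$, where $p>2$. Suppose that its Fourier coefficients on $\partial\Delta$ satisfy \eqref{eqn:bc} for a small $t\ge0$. The series $\sum_{k\ge0}a_kw^k$ is holomorphic on $|w|<\rho$ and uniformly close to $u_0$. The negative part of the Laurent series is the reflection of the positive part in $|w|^2=t$. So $u$ extends, within the chart, to a solution on $D_{s,t}$.

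We have thus replaced the varying domain by the fixed domain $\Delta$, with the boundary condition \eqref{eqn:bc}. In terms of $b_k=a_k\rho^k$, that condition reads
\[
\operatorname{Im}b_0=0,\qquad b_{-k}-(t/\rho^2)^k\,\overline{b_k}=0\quad(k\ge1).
\]
The left-hand sides define a bounded surjective operator from the space of boundary values of $W^{1,p}$-maps to $\R^n$ times the subspace of negative Fourier modes. This operator depends smoothly on $t\in(-\rho^2,\rho^2)$ in the operator norm.

At $t=0$, the sections over $\Delta$ that satisfy the boundary condition are the restrictions of the sections over the sphere that are holomorphic on $|w|<\rho$ and real at $w=0$. Extend $(0,1)$-forms from $\Delta$ to the sphere by zero. Then the linearized problem on $\Delta$, in the variables $(s,u)$, has the same kernel and cokernel as the linearized problem for spheres with $u(0)=g(s)$ and $u(\infty)\in S$. The latter is surjective.

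The implicit function theorem now gives a smooth manifold of solutions on which $t$ is a submersion. Its part with $t\ge0$ is the required chart. These charts are compatible with one another and with the smooth structure for $t>0$, because all of them embed smoothly in the Banach manifold of triples $(s,t,u|_\Delta)$.
\end{proof}

\subsection{Framings of the moduli spaces}\label{ss:frame}
We only need to frame $\cU$ over a compact deformation retract of $T$ that contains $\Sigma$ and $K$ in its interior. So all families below have compact base. Let $\Phi$ be a complex trivialization of $(TX\oplus\C^k)|_T$. One exists by (i) and the construction in Proposition \ref{prop:frame} below. It frames $T$, and we now use it to frame $\cU$.

The manifold $\cU$ is a regular level set of $\nu$, and $TS^2$ is stably trivial. So $T\cU$ is stably the index bundle of the linearized Cauchy--Riemann operators on sections of $u^*TX$ that vanish at $0$. Adding the operator $\bar\partial$ on $\C^k$ changes the index by a trivial bundle. Thus we may work with $E_u=u^*TX\oplus\C^k$, which $\Phi$ trivializes away from $z=0$.

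Fix a tubular neighborhood of $H$, and let $e_s:\{|z|\le\epsilon\}\to X$ be the normal disk at $g(s)$. The normal coordinate of $u(z)$ is $z+O(|z|^2)$. So for small $\epsilon$, the straight-line homotopy from $u$ to $e_s$ on $\{|z|\le\epsilon\}$ meets $H$ only at $z=0$. Let $E_s$ be the bundle obtained by gluing $e_s^*TX\oplus\C^k$, by means of $\Phi$, to the trivial bundle over $\{|z|\ge\epsilon\}$. The homotopy identifies $E_u$ with $E_s$, continuously in $(s,u)$, and compatibly with the trivializations over $\{|z|\ge\epsilon\}$.

Real linear Cauchy--Riemann operators on a fixed bundle form an affine space. So our family deforms linearly to a family of complex linear operators $\bar\partial_s$ on $E_s$, which depend only on $g(s)$ and are standard on $\{|z|\ge2\epsilon\}$. Hence $T\cU$ is stably the pullback of
\[
I=\ind(\bar\partial_s)\in KO(S^2).
\]
The class $I$ is pulled back by the double cover $g$, and $\widetilde{KO}(S^2)=\Z/2$. So $I$ is stably trivial. Its oriented stable trivialization is unique up to homotopy, since $\pi_2(SO)=0$. This defines a framing of $\cU$ that is compatible with the usual orientation.

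Taking transverse fiber products with the proper map $\ev$ gives a homomorphism
\[
\ev^!_\Phi:\Omega_n^\fr(T)\to\Omega_n^\fr .
\]
It does not depend on the generic $J\in\cJ$, because the same construction frames the parametrized moduli space of a path in $\cJ$. Let $e:S^n\to T$ represent the homology class of $\Sigma$ and $K$, and give $S^n$ its bounding framing.

\begin{lemma}\label{lem:theta}
The class $\theta\in C_n$ of $\ev_\Phi^![e]$ does not depend on $\Phi$. For $S\in\{\Sigma,K\}$ with any framing, the class of $\ev^!_\Phi[S\hookrightarrow T]$ in $C_n$ is $2[S]+\theta$.
\end{lemma}
\begin{proof}
After stabilization, two choices of $\Phi$ differ by a map $a:T\to U$ to the stable unitary group. Let $V\subset T$ be the complement of $H$ in a small tubular neighborhood of $\ell$. It has the homotopy type of a circle bundle over $\ell$, and $n>3$. So there is a homotopy equivalence $T\to S^n$ that is constant on $V$. After a homotopy, $a$ factors through this equivalence and is the identity on $V$. For small $\epsilon$, the bundles $E_s$ are then the same for both choices.

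Let $M$ be the fiber product of $e$ and $\ev$. Over the $(n-3)$-skeleton of $M$, the disks $\{|z|\ge\epsilon\}$ form a complex of dimension $n-1$. It maps to $T$, and the boundary circles map to $V$. The composite map to $S^n$ is null-homotopic relative to these circles. So the two trivializations of the bundles $E_u$ are homotopic over this complex, relative to the circles, and the two framings of $\cU$ are homotopic over the skeleton. The same is true of the two framings of $T$, pulled back to $M$. By Lemma \ref{lem:skeleton}, the two framings of $M$ have the same class in $C_n$.

For the second claim, note that $\widetilde\Omega_n^\fr(T)=H_n(T)=\Z$. So $[S\hookrightarrow T]=[S\to\mathrm{pt}]+[e]$ in $\Omega^\fr_n(T)$. On constant maps, $\ev^!_\Phi$ is multiplication by the degree, which is $2$ by Lemma \ref{lem:degree}.
\end{proof}

\begin{proposition}\label{prop:frame}
For $S\in\{\Sigma,K\}$ there are a framing of $S$ and a trivialization $\Phi$ such that $\ev^!_\Phi[S\hookrightarrow T]=0$.
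\end{proposition}
\begin{proof}
Choose a real analytic trivialization $\phi$ of $TS\oplus\R^k$. Its complexification is a holomorphic trivialization of $TX\oplus\C^k$ near $S$. Since $S\hookrightarrow T$ is a homotopy equivalence, it extends to a trivialization $\Phi$ over $T$. We show that the resulting framing of $\ev^{-1}(S)$ extends over $\cW_S$.

As for $\cU$, the bundle $T\cW_S$ is stably the index bundle of the linearized operators at fixed $(s,t)$. The variables $s$ and $t$ and the condition $\nu=1$ contribute stably trivial summands. We again add $\C^k$, now with the boundary condition $\R^k$, and identify $E_u$ with $E_s|_{D_{s,t}}$. By the choice of $\Phi$, the boundary condition becomes the constant subspace $\R^{n+k}$. At $t=0$ it becomes the condition that the value at $\infty$ lies in $\R^{n+k}$.

To see that these index spaces form a bundle up to $t=0$, use compactness to choose $\rho>0$ and $0<t_0<\rho^2/2$ with the following property. Every element of $\cW_S$ with $t\le t_0$ maps $\{\sqrt t\le|w|\le\rho\}$ into the region where $J$ is integrable and $\Phi$ is holomorphic. On this annulus, in the trivialization $\Phi$, the linearized operator is the standard $\bar\partial$. So for $t\le t_0$ we may replace it by its restriction to $\Delta$, with the boundary condition \eqref{eqn:bc} in $\C^{n+k}$. This is a continuous Fredholm family for $t\in[0,t_0]$. For $t>0$, restriction to $\Delta$ identifies its kernels and cokernels with those of the original family. This remains true after adding zeroth order terms, or finite dimensional spaces of forms, that are supported in $\Delta$. So the two descriptions of the index bundle patch together.

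The linear deformation to $\bar\partial_s$ keeps the operators standard on the annulus when $t\le t_0$. It is therefore defined over all of $\cW_S$. We conclude that $T\cW_S$ is stably the pullback of an index bundle $\widetilde I$ over $S^2\times[0,t_{\max}]$. Along $t=0$, taking the imaginary part of the value at $\infty$ gives
\[
\widetilde I\oplus i\R^{n+k}\cong I .
\]
So the trivialization of $I$ gives one of $\widetilde I$ along $t=0$. It extends over $S^2\times[0,t_{\max}]$, and this frames $\cW_S$.

Along the boundary, the same imaginary part is the derivative of $\ev$ normal to $S$, written in the normal framing $i\phi$. Thus the boundary framing is the one induced on $\ev^{-1}(S)$ by the framing of $\cU$ and the normal framing $i\phi$. Up to an overall sign, this is the fiber product framing for the framings $\phi$ of $S$ and $\Phi$ of $T$. By Proposition \ref{prop:W}, its bordism class is zero.
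\end{proof}

\subsection{Proofs of the theorems}\label{ss:proof}
\begin{proof}[Proof of Theorem \ref{thm:disk}]
By Lemma \ref{lem:theta} and Proposition \ref{prop:frame}, we have
\[
2[\Sigma]+\theta=0=2[K]+\theta\qquad\text{in } C_n .
\]
The sphere $K$ is standard, so $[K]=0$. Hence $2[\Sigma]=0$, that is, $2\Sigma\in bP_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m1}]
Let $W$ be an aspherical filling of $Y_f$. Glue it to the surgery cobordism of \S\ref{s:surgery} to get a strong filling $B$ of $(S^{2n-1},\xi_\std)$. It is obtained from $W$ by attaching one $n$-handle. So $\pi_2(W)\to\pi_2(B)$ is onto, and $B$ is aspherical. The co-core of the handle is a Lagrangian disk $D\subset B$ whose boundary is parametrized by $j\circ f$. Therefore $D\cup_jD^n$ is $\Sigma_f$ up to orientation, and Theorem \ref{thm:disk} gives $2\Sigma_f\in bP_{n+1}$.
\end{proof}

\end{document}
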